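\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label={\upshape(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{NaC}{Notations and conventions}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\Loc}{\mathrm{Loc}}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\tr}{tr}

\title{Higgs bundles and the pro-$2$ fundamental group}
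\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the cohomology of the moduli spaces of orthogonal or symplectic Higgs bundles on a curve of genus at least three detects the pro-$2$ fundamental group. More precisely, an element of the profinite mapping class group which acts trivially on the $2$-adic intersection cohomology in infinitely many ranks acts on the pro-$2$ fundamental group by an inner automorphism. We deduce a Torelli theorem for Hitchin systems over number fields and $2$-adic fields. We also show that in large rank every mapping class of a closed surface $\Sigma$ of genus at least three acts with its true order, finite or infinite, on the Donaldson--Thomas cohomology of $\Sigma\times S^1$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivations}

The Donaldson--Thomas (DT) cohomology of the $G$-character stack of a $3$-manifold is a model for the state space of Kapustin--Witten theory \cite{SW}. Its basic building block is the BPS cohomology of \cite{BDIKP}. For a product $\Sigma\times S^1$, Kinjo's multiplicative dimensional reduction \cite{Kin} expresses the BPS cohomology through character varieties of the surface $\Sigma$. One summand is the intersection cohomology of the character variety $\Loc_G(\Sigma)$, or equivalently of the moduli space of semistable $G$-Higgs bundles. These groups are also the subject of the topological mirror symmetry conjecture.

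In type A, the known descriptions of such groups involve only the homology of the surface and of its abelian covers. The cohomology of the smooth twisted $\mathrm{GL}_n$-character varieties is tautological \cite{Mar02}, so the Torelli group acts trivially on it. The corresponding Higgs moduli spaces have abelian motives \cite{HPL}. For $\mathrm{SL}_2$, Prym representations appear \cite{Hit,DWW}; see \cite{Lar} for $\mathrm{SL}_n$. This leaves the following question.

\begin{question}
Outside type A, how much of the fundamental group of a curve is seen by the cohomology of its Hitchin systems?
\end{question}

We show that for the other classical groups the cohomology sees the entire outer action on the pro-$2$ fundamental group. By Mochizuki's theorem, this action is enough to recover a curve over a number field.

\subsection{Main result}

Let $\Sigma$ be a closed oriented surface of genus $g\geq3$. Let $\Gamma$ be its mapping class group, $\hat\Gamma$ the profinite completion of $\Gamma$, and $\Pi$ the pro-$2$ completion of $\pi_1(\Sigma)$. Fix one of the two series $G_N=\mathrm{SO}_N$ and $G_N=\mathrm{Sp}_N$ ($N$ even), and set
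\[
\mathbb V_N=\IH^*(\Loc_{G_N}(\Sigma);\Q).
\]
The group $\Gamma$ preserves a lattice in $\mathbb V_N$, so $\hat\Gamma$ acts on $\mathbb V_N\otimes\Q_2$.

\begin{theorem}\label{main}
If $f\in\hat\Gamma$ has non-trivial image in $\Out(\Pi)$, then $f$ acts non-trivially on $\mathbb V_N\otimes\Q_2$ for all sufficiently large $N$.
\end{theorem}

Let $C$ be a smooth projective curve of genus $g$ over a field $k$ of characteristic zero. Write $\mathbb V_N(C)$ for the $2$-adic intersection cohomology of the moduli space of semistable $G_N$-Higgs bundles on $C_{\bar k}$. It is a representation of $\mathrm{Gal}(\bar k/k)$. A \emph{parallel transport operator} is a family of isomorphisms $\mathbb V_N(C)\cong\mathbb V_N(C')$ induced by one \'etale path in the moduli stack $\mathcal M_{g,\bar k}$. Equivalently, it is a $2$-adic limit of families induced by orientation-preserving diffeomorphisms. The terminology is borrowed from the hyperk\"ahler Torelli theorem \cite{Mar11}.

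\begin{theorem}\label{torelli}
Let $k$ be a subfield of a finitely generated extension of $\Q_2$, for example a number field. Two curves $C,C'$ of genus $g\geq3$ over $k$ are isomorphic over $k$ if and only if some parallel transport operator $\mathbb V_N(C)\cong\mathbb V_N(C')$ is Galois equivariant for infinitely many $N$.
\end{theorem}

Our second application concerns the state space of $\Sigma\times S^1$.

\begin{theorem}\label{order}
Let $f\in\Gamma$. For all sufficiently large $N$, the order of $f$ on $\mathbb V_N$ equals its order in $\Gamma$, finite or infinite. The same holds for the action of $f\times\mathrm{id}$ on the BPS cohomology and on the DT cohomology of the $G_N$-character stack of $\Sigma\times S^1$.
\end{theorem}

For Witten--Reshetikhin--Turaev theory, asymptotic faithfulness is due to Andersen \cite{And} and Freedman--Walker--Wang \cite{FWW}. In that theory, infinite order for pseudo-Anosov classes is the conjecture of Andersen--Masbaum--Ueno \cite{AMU}; see \cite{Det} for recent progress. We do not treat genus two, and we do not prove the converse of Theorem \ref{main}.

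The proof has three parts. In \S\ref{s-flags} we find smooth proper stacks $F_n$ which give components of the $\mathbb G_{\mathrm m}$-fixed locus in every large rank. In \S\ref{s-loops} a Morse--Bott degeneration attaches to each loop in $\Sigma$ a pairing on homology classes of $F_n$. We show that its leading $2$-adic digit is a cyclic Magnus coefficient of the loop. In \S\ref{s-detect} we prove that these coefficients detect $\Out(\Pi)$.

Several ideas come from earlier work. Fixed points are described by prehomogeneous vector spaces in \cite{BCGT}. Pairing cycles in configuration spaces to prove faithfulness goes back to Bigelow \cite{Big}, and Moriyama \cite{Mor} related such cycles to the Johnson filtration for surfaces with boundary. Our local systems are coloured versions of the Heisenberg local systems of \cite{BPS,DRM}, and our pairings are modelled on the curve operators used in \cite{FWW}.

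\begin{NaC}
Except in \S\ref{s-arith}, we work over $\mathbb C$, and $C$ is a curve with underlying surface $\Sigma$ and canonical bundle $K$. The integer $n\geq2$ is always even. The absolute value on $\overline\Q_2$ satisfies $|2|=1/2$.
\end{NaC}

\section{Flags of quadratic bundles}\label{s-flags}

Let $\CS$ be the stack of pairs $\rho=(M,s)$, where $M$ is a line bundle on $C$ and $0\neq s\in\HH^0(M^2)$. Its connected components are smooth and proper. If $D=\operatorname{div}s$ is reduced, then $\rho$ is the same as a double cover branched along $D$. For $x\notin D$ we write $\rho_x$ for its fibre, viewed as a $\{\pm1\}$-torsor or as a free $\Z$-module of rank one.

A \emph{flag of length $r$} is a chain of vector bundles $W_1\to\dots\to W_r$ with $\operatorname{rk}W_i=i$, together with an $\mathcal O_C$-valued symmetric form $q$ on $W_r$. We require that every discriminant $s_i=\det(q|_{W_i})$ be non-zero. Put
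\[
M_i=(\det W_i)^{-1},\qquad \rho_i=(M_i,s_i),\qquad D_i=\operatorname{div}s_i,
\]
and let $\rho_0$ be trivial. Let $\CF_r$ be the stack of flags.

\begin{lemma}\label{flags}
\begin{enumerate}
\item The stack $\CF_r$ is smooth and Deligne--Mumford. Taking fibres at finitely many distinct points of $C$ is a smooth morphism to the stack of the corresponding linear algebra data.
\item The morphism $(\rho_i)\colon\CF_r\to\CS^r$ is proper. The morphism $(\rho_1,\rho_r)\colon\CF_r\to\CS^2$ is smooth where $D_1+D_r$ is reduced.
\item Where all $D_i+D_{i+1}$ are reduced, $\CF_r\to\CS^r$ is finite \'etale with fibre $\prod_{i<r}\prod_{x\in D_i}(\rho_{i-1}\rho_{i+1})_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
A flag is a map from $C$ to $[\mathfrak v/\prod\mathrm{GL}_i]$, where
\[
\mathfrak v=\bigoplus_{i<r}\operatorname{Hom}(\mathbb C^i,\mathbb C^{i+1})\oplus\operatorname{Sym}^2(\mathbb C^r)^\vee .
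\]
It generically lands in the open set where the discriminants are non-zero. This set is one orbit, with stabilizer $\{\pm1\}^r$. Hence the pullback of the tangent complex is a torsion sheaf $\mathcal T$ in degree zero. Neither $\mathcal T$ nor any twist of it has higher cohomology, which gives (i). At a simple zero $x$ of $s_i$, the differential of the $i$-th discriminant on $\mathfrak v$ is non-zero, so $\mathcal T\to M_i^2|_x$ is onto. This gives the second claim of (ii).

Gram--Schmidt orthogonalization, with denominators cleared, gives maps $u_j\colon(M_jM_{j-1})^{-1}\to W_j$. Their images are pairwise orthogonal, and $q(u_j)=s_js_{j-1}$. Pairing with the $u_j$ embeds $W_i$ in $\bigoplus_{j\leq i}M_jM_{j-1}$, with a quotient whose divisor is $\sum_{j\leq i}D_j$. The form $q$ is the restriction of the diagonal form with entries $1/s_js_{j-1}$. Prescribing these divisors, the inclusions $W_i\subset W_{i+1}$ and the regularity of $q$ are closed conditions. So $\CF_r$ is closed in a product of relative Quot schemes over $\CS^r$, which proves properness.

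For (iii), let $x\in D_i$ with $i<r$. Near $x$, the orthogonal complement of $W_{i-1}$ in $W_{i+1}$ is a unimodular lattice containing $u_i$ and $u_{i+1}$, whose norms have simple zeros. Such lattices correspond to the two isotropic lines of the discriminant form, that is, to the square roots of $-s_{i-1}s_{i+1}(x)$. There are no other choices, and the description holds in families.
\end{proof}

Let $F_n$ be the stack of flags of length $n+1$ with $\deg D_i=2$ for $1\leq i\leq n$ and with a trivialization of $\rho_{n+1}$. It is smooth and proper of dimension $2n$. The construction works in families of curves, so $\Gamma$ acts on $\HH^*(F_n;\Q)$.

\begin{proposition}\label{fixed}
For $N\geq(n+2)^2$, the $\Gamma$-representation $\HH^*(F_n;\Q)$ is a subquotient of $\mathbb V_N$.
\end{proposition}

\begin{proof}
Write $N=\sum_{k=1}^r(2m_k+1)$ with $m_1>\dots>m_r\geq0$. We take $m_k\in\Z$ for $\mathrm{SO}_N$ and $m_k\in\frac12+\Z$ for $\mathrm{Sp}_N$. Here $r=n+1$, except for $\mathrm{SO}_N$ with $N$ even, where $r=n+2$ and we extend each flag by $W_{n+2}=W_{n+1}\oplus\mathcal O_C$. For $\mathrm{Sp}_N$ choose a theta characteristic $K^{1/2}$. For $j\geq0$ in $m_1+\Z$, set
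\[
E_j=W_{\#\{k\,:\,m_k\geq j\}}\otimes K^j,\qquad E_{-j}=E_j^\vee,
\]
where $E_0$ is identified with its dual by $q$. The maps of the flag, the form $q$ and their negative transposes define a Higgs field $E_j\to E_{j-1}\otimes K$. This makes $E=\bigoplus E_j$ a $\mathbb G_{\mathrm m}$-fixed $G_N$-Higgs bundle. Generically the Higgs field $e$ has Jordan blocks of sizes $2m_k+1$, graded symmetrically about zero.

We show that $E$ is stable. Passing to the limit under $\mathbb G_{\mathrm m}$, it suffices to consider a non-zero graded, invariant, isotropic subsheaf $E'$. The saturation of $W_i$ in $W_l$ has degree $-1$ or $0$. Indeed, $\deg W_i\geq-1$, and the discriminant of the saturation is non-zero. So $W_l$ is filtered by line bundles of degrees in $[-1,1]$, and all subsheaves of $W_l$ and $W_l^\vee$ have slope at most $1$. Thus
\[
\deg E'\leq\sum_j\bigl(1+(2g-2)j\bigr)\operatorname{rk}E'_j .
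\]
Generically $E'$ is a sum of graded $e$-strings, each running from some degree $j\leq m_k$ down to $-m_k$. If $j=m_k$, the first vector $v$ of the string spans the primitive line of degree $m_k$. Then $\langle v,e^{2m_k}v\rangle\neq0$, which contradicts isotropy. So every string has mean degree at most $-\frac12$, and $\deg E'\leq(2-g)\operatorname{rk}E'<0$.

Let $\mathrm M$ be the Higgs moduli space. A stable fixed point has a unique grading, and the nearby fixed points are its graded deformations. Those of $E$ again come from $F_n$: isomorphisms and generically non-degenerate forms remain so, and $2$-torsion line bundles are rigid. Also $E$ determines the isomorphism class of the flag. Here the two trivializations of $\rho_{n+1}$ are exchanged by $-1\in\mathrm O(W_{n+1})$, since $n+1$ is odd. As $F_n$ is proper, its coarse space is homeomorphic to a union of components of $\mathrm M^{\mathbb G_{\mathrm m}}$. For $\mathrm{Sp}_N$ we get one disjoint copy for each theta characteristic, and we use all of them.

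Filter $\mathrm M$ by attracting sets. The resulting spectral sequence for $\IH^*(\mathrm M)$ degenerates, because the fixed locus is proper and hyperbolic localization preserves purity \cite{Bra}. Our attracting sets lie in the stable locus, which is an orbifold. They therefore contribute the cohomology of our fixed components, up to shifts.

All of this works in families over a dense Zariski open subset of $\mathcal M_g$, whose fundamental group surjects onto $\Gamma$. Non-abelian Hodge theory in families identifies the monodromy of $\IH^*(\mathrm M)$ with $\mathbb V_N$; see \cite[\S9]{Sim} and \cite{dCM}.
\end{proof}

\section{Loop pairings}\label{s-loops}

\subsection{Construction}

Fix a coordinate disc $\Delta\subset\Sigma$ containing disjoint discs $\Delta_1,\Delta_2$ with centres $p_1,p_2$, and fix a small $t>0$. Set $\Sigma^\circ=\Sigma\setminus\Delta$ and $\pi^\circ=\pi_1(\Sigma^\circ)$, with base point on the boundary.

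Let $P$ be the space of tuples $(D_1,\dots,D_n;\rho_1,\rho_3,\dots,\rho_{n-1})$. Here the $D_k\subset\Sigma$ are two-element subsets with $D_k\cap D_{k+1}=\emptyset$, and $\rho_j$ is an isomorphism class of double covers branched along $D_j$. The points of $D_k$ are said to have \emph{colour} $k$. We take $D_0$ and $D_{n+1}$ empty, and $\rho_{-1}$ and $\rho_{n+1}$ trivial. The space $P$ is a covering of the space of coloured configurations, with group $\Lambda=\HH^1(\Sigma;\F_2)^{n/2}$. It carries the rank one local system
\begin{equation}\label{L}
\CL=\bigotimes_{k=0,2,\dots,n}\ \bigotimes_{x\in D_k}(\rho_{k-1}\rho_{k+1})_x .
\end{equation}
This is well defined because each $\rho_j$ occurs an even number of times. Its monodromy is $-1$ when a point circles a point of adjacent colour, and $+1$ when it circles any other point.

By Lemma \ref{flags}(iii), an open substack of $F_n$ is a finite cover of $P$ on which $\CL$ is trivialized. Transfer gives a map
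\[
\tau\colon\HH_*(P;\CL)\to\HH_*(F_n;\Q).
\]
The cover is defined in topological terms, so $\tau$ is equivariant for diffeomorphisms of $\Sigma$. Let $P^\circ\subset P$ be the part where all points lie in $\Sigma^\circ$.

We need a larger version of these spaces. Put $D_0=\{p_1,p_2\}$ and $D_{n+1}=\{p_1+t,p_2+t\}$. Let $\rho_0$ be the cover branched along $D_0$ which is trivial on $\Sigma^\circ$. Let $F^+$ be the stack of flags $V_0\to\dots\to V_{n+1}$ of length $n+2$, indexed from $0$, with these $\rho_0$ and $D_{n+1}$ and with $\deg D_k=4$ for $1\leq k\leq n$. Define $P^+$ like $P$, using four-element subsets and recording $\rho_{n+1}$ as well. Formula \eqref{L} and the map $\tau$ make sense for $P^+$ and $F^+$.

Let
\[
Y=\{(x_1,\dots,x_n)\in\Delta_1^n : x_k\neq x_{k+1}\text{ for }0\leq k\leq n\},\qquad x_0=0,\quad x_{n+1}=t,
\]
with the local system of $\prod_k\sqrt{x_{k+1}-x_k}$. Using both small discs, and taking $\rho_{n+1}$ trivial on $\Sigma^\circ$, we obtain an open embedding $P^\circ\times Y\times Y\subset P^+$. It is compatible with the local systems.

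The simplex $\sigma=\{0<x_1<\dots<x_n<t\}$ is a Borel--Moore cycle in $Y$. It has a standard compact regularization \cite[\S3.2]{AoK}. In each direction normal to a face, this replaces $(0,\epsilon]$ by $-\frac12$ times the circle of radius $\epsilon$. Multiplying by $2^n$ gives an integral compact cycle $\xi$ with Borel--Moore class $2^n\sigma$.

The group $\pi^\circ$ acts on $\HH^{\mathrm{BM}}_*(P^+;\CL)$ by moving the point $p_1+t$. For $\gamma\in\pi^\circ$ and $\alpha,\beta\in\HH_{2n}(P^\circ;\CL)$, we define the \emph{loop pairing} to be the intersection number
\[
b_\gamma(\alpha,\beta)=\langle\gamma_*(\alpha\times\sigma\times\sigma),\ \beta\times\xi\times\xi\rangle\in\Z .
\]
For a diffeomorphism $\phi$ supported in $\Sigma^\circ$ we have
\begin{equation}\label{covariance}
b_{\phi\gamma}(\alpha,\beta)=b_\gamma(\phi^{-1}\alpha,\phi^{-1}\beta).
\end{equation}

\begin{proposition}\label{descent}
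The number $b_\gamma(\alpha,\beta)$ depends only on $\gamma$ and on the classes $\tau\alpha,\tau\beta\in\HH_{2n}(F_n;\Q)$.
\end{proposition}

\begin{proof}
By Lemma \ref{flags}(ii), $F^+$ varies in a smooth proper family when $p_1+t$ moves. Up to a fixed non-zero factor, $b_\gamma(\alpha,\beta)$ is the intersection number of $\gamma_*\tau(\alpha\times\xi\times\xi)$ and $\tau(\beta\times\xi\times\xi)$ in $F^+$. It thus suffices to show that $\tau\alpha=0$ implies $\tau(\alpha\times\xi\times\xi)=0$. We may take $t$ arbitrarily small.

Let $\mathfrak F$ be the total space of the family over a small bidisc in which $\rho_{n+1}$ is branched at $p_1+t_1$ and $p_2+t_2$, and is identified with $\rho_0$ at the origin. Near $p_i$, choose a generator $v$ of $V_0$ whose norm is the coordinate centred at $p_i$. Set
\[
w_i=q(v,-)|_{p_i}\in(V_{n+1}/V_0)^\vee_{p_i}.
\]
By Lemma \ref{flags}(i), $\mathfrak F$ is smooth and the section $(w_1,w_2)$ is transverse to zero. On its zero locus, $q(V_0,-)$ is divisible by $s_0$. Hence there are orthogonal splittings $V_k=V_0\oplus W_k$, and the zero locus is $F_n$. Using $q$, we identify its normal bundle with $W_{n+1}|_{p_1}\oplus W_{n+1}|_{p_2}$.

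Suppose that $W_k$ is non-degenerate at $p_i$, and let $\mathrm{pr}_k$ be the orthogonal projection onto it. Expand the determinant of $q|_{V_k}$ along $v$. Its zero near $p_i$ has coordinate
\begin{equation}\label{zero}
x_k=q(\mathrm{pr}_kw_i)+O(|w|^3).
\end{equation}
For $k=n+1$ this holds along all of $F_n$ and says that $t_i=q(w_i)+O(|w|^3)$.

Now pass to the deformation to the normal cone of $F_n$, with parameter $\lambda$, and impose $t_1/\lambda^2=t_2/\lambda^2=1$. We get a family which is smooth along $\lambda=0$. Its general fibre maps to $F^+$, with $t=\lambda^2$. Its special fibre is the bundle of products of affine quadrics
\[
\mathcal N=\{q(w_1)=q(w_2)=1\}\longrightarrow F_n .
\]
Compact cycles and homologies in $\mathcal N$ deform to the nearby fibres.

Over $P^\circ$, the fibre $W_{n+1}|_{p_i}$ is an orthogonal sum of $n+1$ lines, with orthonormal coordinates $w_{ij}$ defined up to sign. By \eqref{zero}, the function $(x_j-x_{j-1})/t$ specializes to $w_{ij}^2$. Hence the cover in Lemma \ref{flags}(iii) specializes to the cover of $Y\times Y$ by the locus where all $w_{ij}\neq0$; both have degree $2^{2n+2}$. On this locus the local system of the $i$-th copy of $Y$ is trivialized by $\prod_jw_{ij}$.

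The $n$-th homology of an affine quadric is spanned by its real sphere. So the transfer of $\xi$ is homologous to a multiple of that sphere. By averaging, the homology can be chosen to transform under the sign changes of the $w_{ij}$ by their product. It can then be applied in all fibres at once. Consequently $\tau(\alpha\times\xi\times\xi)$ deforms a cycle of $\mathcal N$ which is homologous to a multiple of the preimage of $\tau\alpha$ in an $S^n\times S^n$-bundle, up to a sign on each component of $F_n$. This bundle is defined over all of $F_n$, and it is oriented because $\det W_{n+1}$ is trivial. The class therefore vanishes if $\tau\alpha=0$.
\end{proof}

\begin{corollary}\label{limit}
Suppose that $f\in\hat\Gamma$ acts trivially on $\HH^*(F_n;\Q_2)$. Let $\phi_i$ be diffeomorphisms supported in $\Sigma^\circ$ whose classes converge to $f$. Then $b_{\phi_i\gamma}(\alpha,\beta)$ converges to $b_\gamma(\alpha,\beta)$ in $\Z_2$.
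\end{corollary}

\begin{proof}
By Proposition \ref{descent}, $b_\gamma$ is a bilinear form on a $\Gamma$-stable subspace of $\HH_{2n}(F_n;\Q)$. The classes $\phi_i^{-1}\tau\alpha$ and $\phi_i^{-1}\tau\beta$ converge $2$-adically to $\tau\alpha$ and $\tau\beta$. Now apply \eqref{covariance}.
\end{proof}

\subsection{Computation modulo $2$}

Choose standard generators $a_i,b_i$ of $\pi^\circ$. Choose disjoint curves $c_1,c_2,c_3\subset\Sigma^\circ$ which bound a pair of pants with connected complement, with $c_1,c_2$ isotopic to $a_1,a_2$. Since $g\geq3$, we can arrange that they miss curves representing $a_3$ and $b_3$. The map to the dual graph of $c_1\cup c_2\cup c_3$ induces a surjection $\theta$ from $\pi_1(\Sigma)$ onto the free group $\mathsf F=\langle x,y\rangle$. It sends $b_1,b_2$ to $x,y$ and kills the other generators. The $c_i$ define the three non-zero elements of $\HH^1(\mathsf F;\F_2)$.

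For $1\leq k\leq n$, choose distinct elements $e_k,e'_k\in\{c_1,c_2,c_3\}$. Let $E_k,E'_k$ be parallel copies of them, all $2n$ being disjoint. For a loop $\gamma$, list its successive crossings with these curves. Let $\Phi(\gamma)\in\F_2$ be the number of subsequences of this list which spell a cyclic rotation of
\begin{equation}\label{word}
E'_1E'_2\cdots E'_n\,E_n\cdots E_2E_1 .
\end{equation}

Sending a crossing with $E$ to $1+X_E$ gives a Magnus expansion $\mathsf F\to\F_2\langle X_E\rangle/(X_E^2)$, and $\Phi$ is a sum of its coefficients. Let $I\subset\F_2[\mathsf F]$ be the augmentation ideal. Then the linear extension of $\Phi$ kills $I^{2n+1}$. On $I^{2n}/I^{2n+1}$ it is the sum of the rotations of
\[
e'_1\otimes\dots\otimes e'_n\otimes e_n\otimes\dots\otimes e_1 .
\]
In particular, $\Phi$ extends continuously to $\Pi$.

\begin{proposition}\label{magnus}
There are $\alpha,\beta\in\HH_{2n}(P^\circ;\CL)$ such that
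\[
b_\gamma(\alpha,\beta)\equiv2^n\Phi(\gamma)\pmod{2^{n+1}}
\]
for every $\gamma\in\pi^\circ$ which vanishes in $\HH_1(\Sigma;\F_2)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the cycles.}
Take disjoint parallel copies $A_1,\dots,A_n$ of $a_3$ and $B_1,\dots,B_n$ of $b_3$. Let $T$ be the torus of configurations whose two points of colour $k$ lie on $E_k$ and $B_k$. Define $T'$ in the same way using $E'_k$ and $A_k$.

Moving a point of odd colour $j$ around its curve twists $\rho_j$ by the Poincar\'e dual of that curve. These twists generate a subgroup $\Lambda_T\subset\Lambda$. Moving the point twice around has trivial monodromy in $\CL$. Indeed, the complement of the curve is connected, so the resulting automorphism of $\rho_j$ on it is one sign, which occurs an even number of times in \eqref{L}.

Therefore $\CL$ is trivial on a component of the preimage of $T$ in $P$ exactly when $\rho_{k-1}\rho_{k+1}$ is trivial along $E_k$ and $B_k$ for all even $k\geq2$. The map
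\[
(\lambda_j)_j\longmapsto(\lambda_{k-1}+\lambda_{k+1})_k,\qquad\lambda_{n+1}=0,
\]
is an automorphism of $\Lambda$. So such components exist, and they form one orbit under a subgroup $\Lambda^T\supset\Lambda_T$.

The classes $e_k,e'_k,a_3,b_3$ are independent modulo $2$. Hence $\Lambda_T\cap\Lambda_{T'}=0$ and $\Lambda^T+\Lambda^{T'}=\Lambda$. A basis adapted to both flags of subspaces gives a splitting
\[
\Lambda=\Lambda_\alpha\oplus\Lambda_\beta,\qquad\Lambda_T\subset\Lambda_\alpha\subset\Lambda^T,\qquad\Lambda_{T'}\subset\Lambda_\beta\subset\Lambda^{T'} .
\]
Let $\alpha$ be the $\Lambda_\alpha$-orbit of one such component over $T$, with any orientation and trivialization of $\CL$. Define $\beta$ from $T'$ and $\Lambda_\beta$ in the same way.

We push $\CL$ forward to a local system $\CE$ on the configuration space. Modulo $2$, the coefficient of $\alpha$ is the indicator function of a coset of $\Lambda_\alpha$, and it remains so after transport along any path. Its pairing with the coefficient of $\beta$ is therefore always odd.

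\emph{Step 2: moving the point.}
Consider a graph in $\Sigma$ with the four marked points among its vertices. By a \emph{cell} we mean an assignment of a word in the colours to each edge, using each colour four times. It determines an open $4n$-cell of configurations. The class $\alpha\times\sigma\times\sigma$ is a chain of cells with coefficients in $\CE$. Its graph consists of the $E_k$, the $B_k$ and two segments, each carrying the word $1\,2\cdots n$.

Rotate the first segment onto the positive imaginary axis of $\Delta_1$. Then move its end point vertically out of $\Delta_1$, around $\gamma$, and back to $p_1+t$ vertically from below. We take this \emph{trail} in general position and add it to the graph as we go.

When the moving point crosses an edge, the isotopy drags a finger of that edge around the end of the trail. We collapse the finger onto the part of the trail beyond the crossing. The collapse is the end of a homotopy through homeomorphisms, and it sends forbidden configurations to forbidden ones. So it preserves the Borel--Moore class.

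On a cell with coefficient $v$, its effect is a sum over the following choices. Choose a suffix $w$ of the word on the last edge of the trail. Choose a subword $u$ of the crossed edge to lie on the finger. Then place on the new last edge a shuffle of $w$, $u'$ and the reverse of $u''$, where $u=u'u''$. The covering is trivial for motions within a disc, so each term has coefficient $\pm v$, with $v$ transported in that disc.

If $u$ is non-empty, we say that $u$ is \emph{absorbed}. In this case the terms pair off, by moving the point of $u$ nearest the tip to the other side of the finger. So every absorption multiplies the coefficient by an even integer. If $u$ is a single letter $k$, it is inserted at each position of $w$ with coefficient
\begin{equation}\label{insert}
\pm\bigl(1-(-1)^\nu\bigr)v .
\end{equation}
Here $\nu$ counts the points of colour $k\pm1$ beyond that position, including the moving point, which has colour $n+1$.

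A cell which still has its point on $E_k$ misses $\beta\times\xi\times\xi$. Hence all $n$ of these points must be absorbed, and this already gives a factor $2^n$. Modulo $2^{n+1}$, we may discard all terms with any further absorption.

Suppose now that $w=(j+1)\cdots n$. If $k<j$, then \eqref{insert} always vanishes. If $k>j$, it is non-zero exactly at the two positions next to the existing letter $k$. These give the same cell, so their sum is divisible by $4$ and may be discarded. If $k=j$, it is non-zero only at the front, which gives the word $j\cdots n$.

By induction, the word at the end of the trail in every surviving term is $(j+1)\cdots n$ for some \emph{state} $j\in\{0,\dots,n\}$. The state rises from $k-1$ to $k$ when a point of colour $k$ is left behind on the trail. It falls from $k$ to $k-1$ exactly once, at a crossing with $E_k$. Each such history contributes $\pm2^nv$.

\emph{Step 3: intersecting.}
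Let $C_j\subset Y$ be the Borel--Moore cycle in which $x_1,\dots,x_j$ lie in order on the outgoing ray and $x_{j+1},\dots,x_n$ lie in order on the incoming ray. Its closure meets that of $\sigma$ at one vertex. There the differences $x_k-x_{k-1}$ with $k\neq j+1$ are coordinates. They are positive on $\sigma$ and positive imaginary on $C_j$. Each imaginary half-line meets the regularizing circle once, so $\langle C_j,\xi\rangle=\pm1$.

Moreover, $\sigma$ is homologous to $\sum_{j=0}^n\pm C_j$: deform the segment to the two rays joined outside $\Delta_1$. Since $n$ is even, $\langle\sigma,\xi\rangle$ is odd.

Perturb the integral cycle $\beta\times\xi\times\xi$ to be transverse to all cells. The discarded terms then contribute multiples of $2^{n+1}$. In a surviving term, the point on $B_k$ must lie at $A_k\cap B_k$. Of the two points of colour $k$ on the trail, one must lie in $\Delta_1$ and the other at a crossing with $E'_k$.

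Thus, outside $\Delta_1$, the state performs a closed walk on $\{0,\dots,n\}$ which traverses every edge once in each direction. These walks are the $2n$ rotations of $0,1,\dots,n,\dots,1$. They correspond to the rotations of \eqref{word}. By Step 1, each subsequence counted by $\Phi(\gamma)$ contributes an odd multiple of $2^n$.
\end{proof}

\section{Detecting the pro-$2$ fundamental group}\label{s-detect}

Call an automorphism $\phi$ of $\Pi$ \emph{silent} if $\Phi(\phi\gamma)=\Phi(\gamma)$ for all $n$, all choices of $e_k,e'_k$, and all $\gamma\in\pi^\circ$ which vanish in $\HH_1(\Sigma;\F_2)$. Let $\hat{\mathsf F}$ be the pro-$2$ completion of $\mathsf F$, and let $R$ be the kernel of $\theta\colon\Pi\to\hat{\mathsf F}$.

\begin{lemma}\label{silent}
A silent automorphism preserves $R$.
\end{lemma}

\begin{proof}
Let $L\subset\hat{\mathsf F}$ be the closure of the set of elements $\theta(\phi\gamma)$, where $\theta(\gamma)=1$ and $\gamma$ vanishes in $\HH_1(\Sigma;\F_2)$. It is a normal subgroup on which every $\Phi$ vanishes. It suffices to show that $L=1$. Indeed, $\hat{\mathsf F}$ is torsion-free, so we then get $\phi(R)\subset R$, and equality follows because $\hat{\mathsf F}$ is Hopfian.

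Suppose that $L\neq1$. Embed $\hat{\mathsf F}$ in $\F_2\langle\!\langle X,Y\rangle\!\rangle$ by $x=1+X$ and $y=1+Y$. Take $1\neq w\in L$, and let $\eta$ be the leading term of $w-1$, of degree $d$. Replace $w$ by a commutator with $x$ or $y$ if necessary, and then by its square. We may thus assume that $d$ is even and that $\eta$ has a monomial $u$ involving both letters.

Let $M>2d$ be a power of $2$, and set $n=M+d$. The element
\[
z=([x^M,w]-1)([y^M,w]-1)\in\F_2[L]
\]
has leading term $[X^M,\eta][Y^M,\eta]$, of degree $2n$. Modulo cyclic rotation, this term equals
\[
X^M\eta^2Y^M+X^MY^M\eta^2 .
\]
Consider the word $W=X^Mu^2Y^M$. Since $u^2$ contains $YX$, the cyclic word $W$ does not contain $X^MY^M$. It contains $Y^MX^M$ exactly once. Hence the rotations of $W$ are distinct, and their coefficients in $z$ add up to $1$.

On the other hand, the tensors $e'\otimes e$ with $e\neq e'$ span $\HH^1(\mathsf F;\F_2)^{\otimes2}$. So this sum of coefficients is a sum of values $\Phi(z)$, all of which vanish. This is a contradiction.
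\end{proof}

\begin{proposition}\label{rigid}
Let $f$ lie in the closure of the image of $\Gamma$ in $\Out(\Pi)$. If $f$ preserves every $\Gamma$-translate of $R$, then $f=1$.
\end{proposition}

\begin{proof}
Such elements form a group $\mathcal K$ normalized by $\Gamma$. They preserve all symplectic translates of a proper non-zero subspace of $H=\HH_1(\Sigma;\Q_2)$, so they act on $H$ by $\pm1$.

It suffices to treat those acting by $+1$. For if these are trivial, then $\mathcal K$ centralizes $\Gamma$. But an element acting by $-1$ negates the Johnson homomorphism, so it cannot centralize the Torelli group.

Let $\mathsf L$ be the free Lie algebra on $H$, and put $\omega=\sum[a_i,b_i]$. The graded Lie algebra of the lower central series of $\Pi$ is torsion-free, has trivial centre even modulo $2$, and rationally equals $\mathfrak p=\mathsf L/(\omega)$ \cite{Lab,AsK}. Hence a non-trivial outer automorphism acting trivially on $H$ has a lift whose leading term is a non-inner derivation of $\mathfrak p$ of positive degree.

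Any derivation of $\mathfrak p$ of positive degree lifts to a derivation $D$ of $\mathsf L$ with $D\omega=0$. Indeed, for an arbitrary lift, $D\omega=\sum([a_i,r_i]+[b_i,r'_i])$ with $r_i,r'_i\in(\omega)$, and we can correct $D$ by these elements. If such a $D$ has degree $d$, it has the Hamiltonian \cite{Kon}
\[
h_D=\frac1{d+2}\sum_i(a_i\,Db_i-b_i\,Da_i),\qquad Db_i=\frac{\partial h_D}{\partial a_i},\qquad Da_i=-\frac{\partial h_D}{\partial b_i},
\]
which is a linear combination of cyclic words.

Let $\mathfrak n$ be the span of those $D$ which induce on $\mathfrak p$ either zero or the leading term of a lift of an element of $\mathcal K$. Let $\mathfrak u$ be the Lie algebra generated by the derivations with Hamiltonians $u[v,w]$, where $u,v,w\in H$. These generators span the Johnson image of the Torelli group of $\Sigma^\circ$ \cite{Joh}, so $[\mathfrak u,\mathfrak n]\subset\mathfrak n$. We must show that $\mathfrak n$ acts on $\mathfrak p$ by inner derivations.

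Consider, over $\overline\Q_2$, the scheme
\[
X_m=\Bigl\{(A_i,B_i)\in\mathfrak{sl}_m^{2g}:\sum[A_i,B_i]=0\Bigr\}.
\]
It is reduced and irreducible \cite[Theorem 1.2]{CB}. Let $X'\subset X_m$ be the locus where all matrices other than $B_1,B_2$ vanish. For $D\in\mathfrak n$ we have $\theta(Da_i)=0$, so $\tr h_D$ vanishes on $X'$. The space of these functions is stable under the vector fields defined by $\mathfrak u$.

Choose a point of $X'$ at which $B_1,B_2$ generate $\mathfrak{sl}_m$. It is a smooth point of $X_m$, with tangent space
\[
\{(\dot A_i,\dot B_i):[\dot A_1,B_1]+[\dot A_2,B_2]=0\}.
\]
We claim that $\mathfrak u$ and the tangent space of $X'$ span this space.

Let $u,v$ be Lie words in $b_1,b_2$ of degree at least two, and let $j\geq3$. Starting from $b_j[b_1,b_2]$ and bracketing repeatedly with $b_1[a_j,b_j]$ and $b_2[a_j,b_j]$, we obtain all Hamiltonians $b_ju$. Likewise we obtain all $a_ju$. Their vector fields give arbitrary values of $\dot A_j$ and $\dot B_j$.

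The bracket of $a_3u$ with $b_3v$ is $\pm uv$. It remains to see that the differentials of the functions $\tr(uv)$ span the conormal space to the conjugation orbit of $(B_1,B_2)$. Let $\delta$ be a tangent vector killed by all of them. Then
\[
\tr(\delta u\cdot v)+\tr(u\cdot\delta v)=0,
\]
so $\delta u=0$ for every linear combination $u$ which vanishes at $(B_1,B_2)$. Thus $\delta$ descends to a derivation of $\mathfrak{sl}_m$, which is inner. After subtracting it, $\delta$ kills every $u$. Applying this to $[b_i,u]$ gives $\delta B_i=0$. This proves the claim.

The formal flows of $\mathfrak u$ therefore carry $X'$ onto a formal neighbourhood of our point. Hence $\tr h_D=0$ on $X_m$ for all $D\in\mathfrak n$. This also holds with $\mathfrak{gl}_m$ in place of $\mathfrak{sl}_m$, since adding scalar matrices does not change $\tr h_D$. By reducedness and reductivity, $\tr h_D=\tr(\omega U)$ on $\mathfrak{gl}_m^{2g}$ for an equivariant matrix polynomial $U$.

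By \cite{Pro}, $U$ is a sum of words multiplied by products of traces, and there are no trace identities in degrees less than $m$. Take $m$ large and compare the terms with a single trace. We get $h_D=\omega u$ as a cyclic word, for some $u$ in the tensor algebra. Its cyclic derivatives show that $D$ acts as $-\mathrm{ad}(u)$ on the enveloping algebra of $\mathfrak p$. Since $\mathfrak p$ is a direct summand of its enveloping algebra under the adjoint action, $D$ is inner on $\mathfrak p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $f$ acts trivially on $\mathbb V_N\otimes\Q_2$ for infinitely many $N$. By Proposition \ref{fixed}, it acts trivially on $\HH^*(F_n;\Q_2)$ for all $n$. Choose $\phi_i$ as in Corollary \ref{limit}. After passing to a subsequence, they converge in $\operatorname{Aut}(\Pi)$ to a lift of $f$.

This lift is silent by Corollary \ref{limit} and Proposition \ref{magnus}. So $f$ preserves $R$ by Lemma \ref{silent}. The same holds for all $\Gamma$-conjugates of $f$. By Proposition \ref{rigid}, $f$ is trivial in $\Out(\Pi)$.
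\end{proof}

\section{Applications to curves over number fields}\label{s-arith}

The relative moduli space of Higgs bundles is defined over $\Q$, and over $\mathbb C$ it is topologically locally trivial \cite{Sim,dCM}. So the direct image of its intersection complex is lisse and compatible with passage to fibres. Thus the Galois representations $\mathbb V_N(C)$ are the stalks of a lisse $\Q_2$-sheaf on $\mathcal M_{g,\Q}$. Its geometric monodromy is the action of $\hat\Gamma$ on $\mathbb V_N\otimes\Q_2$.

\begin{proof}[Proof of Theorem \ref{torelli}]
An isomorphism over $k$ gives a Galois invariant path in $\mathcal M_{g,\bar k}$, and hence an equivariant parallel transport operator.

Conversely, let $p$ be a path from $C$ to $C'$ whose transport is equivariant for infinitely many $N$. For each $s\in\mathrm{Gal}(\bar k/k)$, the loop $p^{-1}\circ s(p)\in\hat\Gamma$ acts trivially on $\mathbb V_N(C)$ for these $N$. By Theorem \ref{main}, it is trivial in $\Out(\Pi)$.

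Therefore $p$ induces an outer isomorphism between the geometric pro-$2$ fundamental groups of $C$ and $C'$ which commutes with the outer Galois actions. These groups have trivial centre, so it extends to an isomorphism of the geometrically pro-$2$ fundamental groups over $\mathrm{Gal}(\bar k/k)$. Mochizuki's theorem \cite[Theorem A]{Moc} states that, for hyperbolic curves over a subfield of a finitely generated extension of $\Q_2$, every such isomorphism comes from an isomorphism of curves.
\end{proof}

\section{Applications to the DT cohomology of $\Sigma\times S^1$}

Theorem \ref{main} allows a mapping class of infinite order to act on $\mathbb V_N$ with finite orders tending to infinity. We exclude this by a $2$-adic estimate whose rate does not depend on $n$.

Fix $n,\alpha,\beta$, and extend $\gamma\mapsto b_\gamma(\alpha,\beta)$ to a linear function $b$ on $\Z[\pi^\circ]$. Let $I$ now denote the augmentation ideal of this ring, and put $J_m=\sum_{2i+j\geq m}2^iI^j$.

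\begin{lemma}\label{small}
There is a constant $c$ such that $|b(z)|\leq c\,2^{-m/2}$ for all $m$ and all $z\in J_m$.
\end{lemma}

\begin{proof}
Let $Q_d$ be the pure braid group of $d$ points on $\Sigma\setminus\{p_1,p_2,p_2+t\}$. A \emph{meridian} is a loop in which one point circles another point or a puncture. Put $r=2^{-1/2}$. Call a finite-dimensional $\overline\Q_2$-representation of $Q_d$ \emph{small} if it has an ultrametric norm with $\|h-1\|\leq r$ for all $h$, and $\|h-1\|\leq r^2$ for all meridians.

Smallness passes to subquotients. It also passes to extensions: it can be checked on finitely many elements, whose off-diagonal blocks can be rescaled. It suffices to show that $\HH^{\mathrm{BM}}_*(P^+;\CL)\otimes\overline\Q_2$ is small for $Q_1$.

First, let $V$ be small for $Q_{d+1}$, and let $S$ be the free group $\ker(Q_{d+1}\to Q_d)$. We claim that $\HH^*(S,V)$ is small for $Q_d$. Define the norm of a cocycle $\zeta$ by
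\[
\|\zeta\|=\max\Bigl(\sup_{u\in S}\|\zeta(u)\|,\ r^{-1}\!\!\sup_{z\text{ meridian}}\|\zeta(z)\|\Bigr).
\]
We use the identity
\[
\zeta(uzu^{-1})-\zeta(z)=(1-uzu^{-1})\zeta(u)+(u-1)\zeta(z).
\]
It shows that the norm is finite and can be computed on any standard system of generators. It also shows that $\|\zeta(u)\|\leq r\|\zeta\|$ if $u$ is a product of commutators and meridians.

For $h\in Q_{d+1}$, write
\[
(h\zeta-\zeta)(u)=(h-1)\zeta(h^{-1}uh)+\zeta(h^{-1}uh)-\zeta(u).
\]
Conjugation by $h$ preserves classes in $\HH_1(\Sigma)$ and the $S$-conjugacy class of each meridian. Hence $\|h\zeta-\zeta\|\leq r\|\zeta\|$. A meridian of $Q_d$ lifts to a meridian $h$ which fixes all elements of a suitable standard system except two meridians, and conjugates these by their product. The same formulas then give $\|h\zeta-\zeta\|\leq r^2\|\zeta\|$. This proves the claim.

Now order the points in $P^+$ and stratify by coincidences. Each stratum of the configuration space is an ordered configuration space of $\Sigma$ minus four points. On it, the direct image $\CE$ of $\CL$ extends to a representation of some $Q_d$. By Poincar\'e duality, the Hochschild--Serre spectral sequence and the claim, it is enough to show that $\CE$ is small.

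Consider the braids all of whose strands vanish in $\HH_1(\Sigma;\F_2)$; they include the meridians. They fix every $\rho_j$. They act on $\CE$ by scalars $\pm1$, since twisting $\rho_j$ by $\lambda\in\HH^1(\Sigma;\F_2)$ changes \eqref{L} only by a product of stalks of $\lambda$. So $Q_d$ acts through a central extension of an elementary abelian $2$-group by a subgroup of $\{\pm1\}$.

In an irreducible representation of such a group, every element is a fourth root of unity times a tensor product of words in
$\bigl(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\bigr)$ and $\bigl(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\bigr)$.
In the basis $(1,1),(\sqrt2,0)$, both matrices are congruent to $1$ modulo $\sqrt2$. So are the fourth roots of unity, and $-1\equiv1\pmod2$. Hence $\CE$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{order}]
The map $\Gamma\to\Out(\Pi)$ is injective. Indeed, $\pi_1(\Sigma)$ is conjugacy $2$-separable \cite{Par}, and its class-preserving automorphisms are inner \cite{Gro}. If $f$ has finite order, the claim about $\mathbb V_N$ follows by applying Theorem \ref{main} to its powers.

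Let $f$ have infinite order. By Proposition \ref{fixed}, it suffices to find one $n$ such that $f$ has infinite order on $\HH^*(F_n;\Q)$. Suppose that there is none.

Choose $e\geq1$ such that $f^e$ acts trivially on $\HH_1(\Sigma;\F_2)$. Let $\phi$ be a diffeomorphism supported in $\Sigma^\circ$ which represents a conjugate of $f^e$. Then $(\phi-1)I\subset2I+I^2$, so $(\phi-1)J_m\subset J_{m+1}$. Applying the identity $\phi^2-1=(\phi-1)^2+2(\phi-1)$ twice, we find that $\psi=\phi^4$ satisfies $(\psi-1)J_m\subset J_{m+4}$. By Lemma \ref{small},
\[
b(\psi^l\gamma)=\sum_{k\geq0}\binom lk\,b\bigl((\psi-1)^k\gamma\bigr),\qquad\bigl|b\bigl((\psi-1)^k\gamma\bigr)\bigr|\leq c\,4^{-k}.
\]
Since $|k!|\geq2^{-k}$, this is a power series in $l$ converging on the closed unit disc. It is periodic in $l$ by \eqref{covariance} and Proposition \ref{descent}. By Strassmann's theorem it is constant.

Proposition \ref{magnus} now shows that $\psi$ is silent. This holds for every conjugate of $f^{4e}$. Lemma \ref{silent} and Proposition \ref{rigid} give $f^{4e}=1$, a contradiction.

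Finally, the BPS sheaf of $\Loc_{G_N}(\Sigma)$ is pure \cite[\S7.2]{BDIKP}. It is the constant perverse sheaf on the locus of irreducible representations, which is dense \cite{Li}. So the intersection complex is a canonical direct summand of it. By multiplicative dimensional reduction \cite[Theorem 1.2]{Kin}, it is also a canonical summand of the BPS sheaf of $\Sigma\times S^1$, supported on the constant loops.

On this summand, $f\times\mathrm{id}$ induces the natural action up to a scalar on each irreducible component. A mapping class which preserves a component fixes its lowest intersection cohomology group. So if a power of $f\times\mathrm{id}$ acts trivially on the BPS cohomology, these scalars are $1$, and the same power of $f$ acts trivially on $\mathbb V_N$. The BPS cohomology is a canonical subspace of the DT cohomology \cite{BDIKP}, which completes the proof.
\end{proof}

\end{document}
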